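\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\tu}{\tilde u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Global regularity for the electron Euler-Poisson system]{Global regularity for the one-dimensional electron Euler-Poisson system with small non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

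\begin{abstract}
The Euler-Poisson system for electrons is a quasilinear hyperbolic system with quadratic nonlinearity. In one dimension, small solutions are known to be global when the data decay at spatial infinity in a weighted norm. In this paper, we remove the decay assumption. For a class of pressure laws containing all $\gamma$-laws, all data which are small in a sufficiently high Sobolev space generate global solutions. These solutions stay small, satisfy a space-time $L^6$ bound, and tend to the equilibrium uniformly in space. This proves the global existence statement of the Ifrim-Tataru conjecture on one-dimensional defocusing flows for this system. The proof combines normal-form transformations with transport correctors, which control the crossing of two waves by their $L^2$ norms alone.
\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

A plasma can be described as two compressible fluids, ions and electrons, coupled by their electrostatic field. The large mass ratio leads to two one-fluid models. On slow time scales the electrons follow the Boltzmann relation, which gives the Euler-Poisson system for ions. On fast time scales the ions form a fixed background. In one dimension and in normalized units, the electron density $n$, the velocity $v$ and the field $E$ then satisfy
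\begin{equation}\label{EP}
\begin{cases}
\p_tn+\p_x(nv)=0,\\
\p_tv+v\p_xv+n^{-1}\p_xP(n)=E,\\
\p_xE=n-1,
\end{cases}
\end{equation}
with $E\to0$ at infinity. We assume that the pressure $P$ is real analytic near $n=1$ and that
\begin{equation}\label{press}
P'(1)=1,\qquad 6+6P''(1)+P'''(1)>0.
\end{equation}
The first condition is a normalization. For $P(n)=n^\gamma/\gamma$ the second quantity equals $(\gamma+1)(\gamma+2)$, so every $\gamma\ge1$ is allowed.

Large solutions of the electron system can form shocks \cite{GT}. For small solutions the field produces Klein-Gordon dispersion, which competes with steepening. Global small irrotational solutions were constructed by Guo \cite{G} in three dimensions, and by Ionescu and Pausader \cite{IP} and Li and Wu \cite{LW} in two. Guo, Han and Zhang \cite{GHZ} proved the absence of shocks in one dimension. For one-dimensional quasilinear Klein-Gordon equations, see Delort \cite{D2} and Stingo \cite{St}. These one-dimensional results require spatially localized data, from which they derive pointwise decay at the rate $t^{-1/2}$.

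For data of size $\e$ in an unweighted Sobolev space there is no such rate. The local theory gives a lifespan $\e^{-1}$. For general Klein-Gordon equations, lifespans of about $\e^{-4}$ are due to Delort \cite{D1} in the semilinear case and to Huang, Ifrim and Tataru \cite{HIT} in the quasilinear case. Ifrim and Tataru \cite{IT1} conjectured that one-dimensional dispersive flows with a defocusing cubic nonlinearity have global solutions for small data, without localization. They proved this for semilinear and quasilinear cubic Schr\"odinger flows \cite{IT1,IT3} and for semilinear cubic equations with more general dispersion relations \cite{IT4}. These theorems do not cover \eqref{EP}, which is quadratic and quasilinear, and whose group velocities accumulate at the characteristic speeds. To our knowledge, the global problem for \eqref{EP} with non-localized data has remained open.

Our starting point comes from the ion system. Extending \cite{LP}, Liu, Lu and Pu \cite{LLP} justified the approximation of ion-acoustic waves by two counter-propagating NLS packets. They absorb the interaction of the packets into correctors which solve transport equations, and they bound these correctors for all time without spatial weights \cite[Lemma 3.3]{LLP}. In this paper, we apply such correctors to every pair of frequency components of an arbitrary small solution of \eqref{EP}, and prove the following theorem.

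\begin{theorem}\label{T1}
Assume \eqref{press}. There is an absolute constant $s_0$ such that for every integer $s\ge s_0$ there exist $\e_0,C>0$ with the following property. If
\[
\|E_0\|_{H^{s+1}(\R)}+\|v_0\|_{H^s(\R)}\le\e\le\e_0,\qquad n_0=1+\p_xE_0,
\]
then \eqref{EP} has a unique global solution $(E,v)\in C(\R;H^{s+1}\times H^s)$ with these data. It satisfies
\[
\sup_{t\in\R}\|(E,v)(t)\|_{H^{s+1}\times H^s}\le C\e,\qquad
\|(n-1,\p_xv)\|_{L^6(\R^2)}\le C\e^{2/3},
\]
and $\|(n-1,v,E)(t)\|_{L^\infty}\to0$ as $t\to\pm\infty$.
\end{theorem}

We comment on the proof. In its differential form, the corrector argument is an interaction Morawetz estimate, as in \cite{CKSTT,PV}. The overall scheme is that of Ifrim and Tataru \cite{IT1,IT3,IT4}. From them we take the density-flux identities with quartic corrections, the division of the quartic symbol, and the joint bootstrap of energy, translated bilinear and $L^6$ bounds. We also use normal forms \cite{Sh}, modified energies \cite{HITW} and frequency envelopes \cite{T}. All the estimates we need are proved below. Three points are specific to the present problem.

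First, the normal form which removes the quadratic terms loses derivatives. We use it only for waves of comparable frequency, where the estimates can afford any fixed polynomial loss.

Second, a wave of high frequency $\la$ crosses a wave of frequency $\mu\ll\la$ with relative speed as small as $\mu^{-2}$. Here no loss in $\la$ is allowed. We construct a modified energy density whose corrections lose only powers of the low frequencies.

Third, the effective cubic coefficient is defocusing by \eqref{press}, but it vanishes to fourth order at frequency zero. The Morawetz estimate therefore controls only sextic expressions with four derivatives. In Lagrangian coordinates, all error terms turn out to carry enough derivatives.

\begin{remark}
We do not compute $s_0$, and we do not describe the asymptotic profile. The proof uses the strict convexity of the dispersion relation, so it does not apply to the ion system.
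\end{remark}

\textbf{Notations.} We write $f(x)=\int\hat f(k)e^{ikx}dk$, $D=-i\p_x$, $f^z(x)=f(x+z)$ and $\om(k)=\langle k\rangle=(1+k^2)^{1/2}$. A Fourier multiplier is identified with its symbol. The letters $\la,\mu$ denote numbers in $\{1,2,4,\dots\}$. We fix an even smooth partition $1=\sum\Pi_\la$, with $\Pi_1$ supported in $|k|\le2$ and $\Pi_\la$ in $\la/2\le|k|\le2\la$ for $\la\ge2$, and put $f_\la=\Pi_\la f$. The norm $\|\cdot\|_q$ is that of $L^q([0,T]\times\R)$, and $\|\cdot\|_*$ is that of $L^\infty_tL^1_x$. Constants $C$ and implicit constants may depend on $s$ and $P$, but not on $T$, $\e$ or the frequencies. The letter $N$ denotes an absolute exponent, \emph{independent of $s$}, which may increase from line to line. We take $s$ large compared with $N$, and then $\e$ small.

Section 2 explains the basic ideas. In Section 3 we reformulate the system and reduce Theorem \ref{T1} to a bootstrap statement. Section 4 contains the multilinear estimates. The corrected densities are constructed in Sections 5 and 6. Section 7 proves the interaction estimates, and Section 8 concludes.

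\section{\textbf{The basic ideas}}

\subsection{\textbf{Transport correctors}}
The corrector equation of \cite{LLP} has the form
\[
(\p_t-c\p_x)I=F^+(x+ct)\,|F^-(x-ct)|^2 .
\]
Its solution with zero data is $F^+$ times an increment of the primitive of $|F^-|^2/2c$. Thus the total effect of one wave on another is bounded by its mass divided by their relative speed. The next lemma is the version of this fact that we need. It requires only approximate conservation laws for the two waves.

\begin{lemma}\label{cross}
Let $\p_tf+\p_xj=r$ and $\p_tf'+\p_xj'=r'$ on $[0,T]\times\R$, where all functions are smooth and integrable together with their derivatives. Then
\[
\Big|\iint(jf'-fj')\,dxdt\Big|\le2\|f\|_*\|f'\|_*+\|f\|_*\|r'\|_1+\|r\|_1\|f'\|_* .
\]
\end{lemma}
\begin{proof}
The corrector $I=\int_{-\infty}^xf'$ satisfies $|I|\le\|f'\|_*$, $\p_xI=f'$ and $\p_tI=-j'+\int_{-\infty}^xr'$. Integrate $\frac d{dt}\int fI\,dx$ over $[0,T]$.
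\end{proof}

\subsection{\textbf{Uniform estimates}}
For waves with different speeds, Lemma \ref{cross} bounds their product in $L^2_{t,x}$. For waves with nearly equal speeds, we apply it to the mass of one wave and the momentum of the other. This bounds the derivative of their product in $L^2_{t,x}$, together with a sextic term which has the right sign in the defocusing case.

Conversely, these space-time bounds control the sources $r$, once normal forms have removed the cubic and most of the quartic terms. The two kinds of estimates close on each other with constants independent of $T$.

\section{\textbf{Reformulation and restatement of Theorem \ref{T1}}}

\subsection{\textbf{Reformulation}}
The first and third equations in \eqref{EP} give $\p_tE=-nv$. Hence $X=x+E(t,x)$ is a mass coordinate. Write its inverse as $x=X+y(t,X)$. Then
\[
y=-E,\qquad \p_ty=v,\qquad 1+\p_Xy=1/n .
\]
For small solutions and integer $s\ge2$, this change of variables is invertible, and the $H^{s+1}\times H^s$ norms of $(E,v)$ and $(y,\p_ty)$ are comparable. Writing $x$ again for $X$, we obtain
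\begin{equation}\label{KG}
\p_t^2y+y=\p_x\sigma(w),\qquad w=\p_xy,\qquad \sigma(w)=P(1)-P\big((1+w)^{-1}\big).
\end{equation}
Here $\sigma(w)=w+F(w)$, where $F(w)=\alpha w^2+\beta w^3+\cdots$ is analytic. Condition \eqref{press} says that $\beta>0$. From now on $n$ denotes the degree of a multilinear expression.

Set
\[
u=i\om y-\p_ty,\qquad h=\om^{-1}Du .
\]
Then $w=\re h$ and $\p_xu=i\om h$, and
\begin{equation}\label{u}
\p_tu=-i\om u-\p_xF(w),\qquad
i\p_th=\om h+D^2\om^{-1}F(w),\qquad
\p_tw=i\om w-\p_xu .
\end{equation}
We use the standard local theory \cite{K} in the following form. Small data $u(0)\in H^s$, $s\ge2$, have a unique local solution in $C_tH^s$. It depends continuously on the data, keeps any additional Sobolev regularity, and continues as long as $\|u\|_{H^2}$ stays small.

\subsection{\textbf{Restatement of Theorem \ref{T1}}}

\begin{theorem}\label{T2}
Let $\beta>0$, $s\ge s_0$ and $\|u(0)\|_{H^s}\le\e\ll1$. Then the solution of \eqref{u} is global, and
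\[
\sup_t\|u(t)\|_{H^s}\lesssim\e,\qquad \|h\|_{L^6(\R^2)}+\|\om h\|_{L^6(\R^2)}\lesssim\e^{2/3}.
\]
\end{theorem}

Define the frequency envelope
\[
c_\la=\la^{-s}\Big(\la^{-1}+\e^{-1}\sum_\mu\min(\la/\mu,\mu/\la)\,\mu^s\|u_\mu(0)\|_{L^2}\Big).
\]
It satisfies $\|u_\la(0)\|_{L^2}\le\e c_\la$, $\sum\la^{2s}c_\la^2\lesssim1$ and $\la^{-s-1}\le c_\la\lesssim\la^{-s}$. Moreover $(\la/\mu)^{s-1}\le c_\mu/c_\la\le(\la/\mu)^{s+1}$ for $\mu\le\la$.

Let $\Gamma\ge8$ be a large absolute constant, to be fixed in Section 7. Consider the following bounds, required for all $z\in\R$:
\begin{align}
\|u_\la\|_{L^\infty_tL^2_x}&\le2\e c_\la,\tag{B1}\label{B1}\\
\|u_\la u_\mu^z\|_2&\le\e^{8/5}c_\la\mu^{-s/10}&&(\la\ge8\mu),\tag{B2}\label{B2}\\
\|\p_x(u_\la\bar u_\mu^z)\|_2+\|u_\la^zh_\mu^2\|_2&\le\e^{9/5}\la^{-9s/5}&&(\Gamma^{-1}\le\la/\mu\le\Gamma).\tag{B3}\label{B3}
\end{align}

\begin{proposition}\label{boot}
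Let $u\in C([0,T];H^\infty)$ solve \eqref{u} and satisfy \eqref{B1}--\eqref{B3}. Then these bounds hold with the factors $2\e$, $\e^{8/5}$, $\e^{9/5}$ replaced by $\frac32\e$, $C\e^{17/10}$, $C\e^2$, respectively.
\end{proposition}

In Sections 4--7, $u$ is a solution as in this proposition.

\section{\textbf{The multilinear estimates}}

\subsection{\textbf{Tame expressions}}
Write $f^+=f$ and $f^-=\bar f$. For signs $\iota_1,\dots,\iota_n$ put
\[
\Lambda(m;f_1^{\iota_1},\dots,f_n^{\iota_n})(x)=\int m(k)\prod_i\big[\hat f_i(k_i)e^{ik_ix}\big]^{\iota_i}dk,
\]
\[
\Delta=\sum_i\iota_ik_i,\qquad \Phi=\sum_i\iota_i\om(k_i).
\]
Thus $k_i$ is the frequency before conjugation. The derivative $\p_x$ multiplies the symbol by $i\Delta$, and differentiation along the linear flow multiplies it by $-i\Phi$. We call the expression \emph{gauge invariant} if $\sum\iota_i=0$.

A \emph{monomial} of degree $n$ is a product of $n$ factors, each a translate of some $u_\la^\pm$ or $h_\la^\pm$. We list their dyadic frequencies as $\la_1\ge\dots\ge\la_n$. The factors $h_\la^\pm$ are called \emph{differentiated}. Note that $h_\la$ is the convolution of $u_\la$ with a kernel of bounded $L^1$ norm, and conversely if $\la\ge2$. So every factor with $\la\ge2$ counts as differentiated. Two factors are \emph{separated} if their frequencies have ratio at least $8$. We also allow one pair of factors $f^\iota,g^{\iota'}$ to be replaced by the \emph{difference pair} $\Lambda(k_1-k_2;f^\iota,g^{\iota'})$.

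All expressions below are series of multilinear expressions in $u,h$ and possibly $u^z,h^z$. After a dyadic decomposition of the arguments, each piece is an integral of monomials against a finite measure in the translations. The total mass of this measure is the \emph{weight} of the piece. An expression is \emph{tame} if its weights are at most $C^n\la_1^N$.

A symbol of fixed degree is called tame if $|\p^am|\le C_a\langle k\rangle^{N_a}$ for all multi-indices $a$, with absolute exponents $N_a$. Such a symbol defines a tame expression. Since $F$ is analytic, $F(w)$ is tame. Tameness is preserved by a bounded number of products and substitutions. We shall use the following elementary fact.

\smallskip
(D) \emph{A tame symbol which vanishes on a linear subspace is a combination of the linear forms defining that subspace. The coefficients are tame and are supported within a bounded distance of the support of the symbol.}
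\smallskip

\noindent Indeed, one uses Taylor's formula within distance one of the subspace, and division elsewhere.

Write $A\gtrsim_nB$ for $A\ge n^{-N}B$. Factors $n^{Ns}$ will be absorbed into $C^n$. An expression has \emph{level $\la$} if all its pieces satisfy
\[
\la_2\gtrsim_n\max(\la,\la_1).
\]
It is \emph{high} at level $\la$ if in addition $\la_3\gtrsim_n\la^{1/2}$. Both properties survive a bounded enlargement of the support. They also survive the substitution of a product for one argument. This is because some new factor has frequency $\gtrsim_n$ that of the argument, and a much larger frequency can occur only together with a second one of comparable size.

By \eqref{B1} and Bernstein's inequality, $\|u_\la\|_\infty\lesssim\e\la^{1/2-s}$. Place the two highest factors in $L^2_x$ and the others in $L^\infty$. For a tame expression $f$ of level $\la$ and degree at least $n$, this gives
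\begin{equation}\label{fixed}
\|f\|_*\lesssim\e^n\la^{N-2s},\qquad\text{and}\qquad \|f\|_*\lesssim\e^3c_\la^2\quad\text{if $f$ is high and $n\ge3$}.
\end{equation}

\subsection{\textbf{Space-time bounds}}
We record two consequences of the bootstrap assumptions. First, the pointwise identity
\[
|f_xg-fg_x|^2=|\p_x(f\bar g)|^2-\p_x|f|^2\,\p_x|g|^2
\]
shows that the bound \eqref{B3} holds, up to a constant, for every difference pair with frequency ratio at most $\Gamma$, whatever the signs. Second, H\"older's inequality gives
\begin{equation}\label{holder}
\|fg_1g_2\|_2^2\le\|fg_1^2\|_2\|fg_2^2\|_2 .
\end{equation}
Consider a product of three factors, two of them differentiated. If no two are separated, its $L^2$ norm is $\lesssim\e^{9/5}\la_1^{-9s/5}$ by \eqref{B3} and \eqref{holder}. Otherwise, by \eqref{B2}, its $L^2$ norm is
\begin{equation}\label{triple}
\lesssim\e^{13/5}c_{\la_1}\la_2^{1/2-s}\la_3^{-s/10}.
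\end{equation}

A monomial is \emph{admissible}, with \emph{excess} $d$, in either of the following cases.
\begin{itemize}
\item[(I)] $n\ge5$, it contains a difference pair or a separated pair, and two of the other factors are differentiated. Then $d=n-5$.
\item[(II)] $n\ge6$, it has no difference pair, and four factors are differentiated. Then $d=n-6$.
\end{itemize}

\begin{lemma}\label{multi}
Let $M$ be admissible with $\la_2\gtrsim_n\la_1$. Put $\theta=\la_1$ if $M$ contains a difference pair, and $\theta=1$ otherwise. Then
\begin{equation}\label{M1}
\|M\|_1\le C^n\e^{17/5+d}\,\theta\,c_{\la_1}^2\la_3^{-s/2}\prod_{i\ge5}\la_i^{-1}.
\end{equation}
If $d\ge1$, then also
\begin{equation}\label{M2}
\|M\|_1\le C^n\e^{17/5+d}\,\theta\,\la_1^{-s}\la_4^{-27s/10}\prod_{i\ge5}\la_i^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
In each case we place two groups of factors in $L^2$ and the rest in $L^\infty$.

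Suppose first that $\la_2\le4$. Then $\la_1\le4n^N$, and all frequency factors can be absorbed into $C^n$. In case (I), use the given pair and a triple containing two differentiated factors. They contribute $\e^{8/5}\e^{9/5}$. In case (II), use two such triples, which contribute $\e^{18/5}$.

Now let $\la_2\ge8$. In the first two cases below we expand the difference pair, if there is one, at the cost of the factor $\theta$.

If $\la_{n-1}\le\la_2/8$, apply \eqref{B2} to the pairs $(1,n)$ and $(2,n-1)$. This gives
\[
C^n\theta\,\e^{n-4/5}c_{\la_1}c_{\la_2}(\la_{n-1}\la_n)^{-s/10}\prod_{i=3}^{n-2}\la_i^{1/2-s}.
\]

If $\la_{n-1}>\la_2/8$ and $\la_n\le\la_1/8$, the factors $2,\dots,n-1$ are differentiated and not separated. The pair $(1,n)$ and the triple $(2,3,4)$ give
\[
C^n\theta\,\e^{n-8/5}c_{\la_1}\la_n^{-s/10}\la_2^{-9s/5-(n-5)(s-1/2)}.
\]

In the remaining case no two factors are separated, and all are differentiated. Use the difference pair and a triple in case (I), and two triples in case (II). This gives
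\[
C^n\e^{18/5+d}\la_1^{-18s/5-d(s-1/2)}.
\]
For large $s$, each of the three bounds implies \eqref{M1}, and also \eqref{M2} when $d\ge1$.
\end{proof}

Summing over the frequencies and the degree, we obtain the following.

\begin{corollary}\label{sum}
Let $r$ be tame, of level $\la$, and composed of admissible monomials.
\begin{itemize}
\item[(i)] We have $\|r\|_1\lesssim\e^{17/5}\la^{N-2s}$.
\item[(ii)] If $r$ is high, then $\|r\|_1\lesssim\e^{17/5}c_\la^2$.
\item[(iii)] If all its monomials have $d\ge1$ and $\la_4\gtrsim_n\la$, then $\|r\|_1\lesssim\e^{22/5}\la^{N-37s/10}$.
\end{itemize}
\end{corollary}

\section{\textbf{The normal-form transformations with polynomial loss}}

The triangle inequality in $\R^2$ gives
\begin{equation}\label{nonres}
\om(k)+\om(l)-\om(k+l)\ge\sqrt{4+(k+l)^2}-\om(k+l)\ge1/\om(k+l).
\end{equation}
We also use $\om''=\om^{-3}>0$. By \eqref{u}, the time derivative of an expression in $h,\bar h$ with real symbols has purely imaginary symbols.

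\subsection{\textbf{Correction of densities}}

\begin{lemma}\label{divide}
Let $S$ be a real-valued tame expression in $h,\bar h$, of level $\la$ and degree at least three. Assume that its symbols are purely imaginary, and that its cubic and quartic symbols are tame. Then
\[
S+\p_t(m_3+m_4)+\p_x(j_3+j_4+j_5)=r,
\]
where the subscripts denote degrees and the following hold.
\begin{itemize}
\item[(a)] All terms are real-valued, tame and of level $\la$. They are high if $S$ is high.
\item[(b)] All factors of $m_3,m_4,j_3,j_4$, and four factors of $j_5$, are differentiated. The monomials of $r$ are admissible.
\item[(c)] If $S$ has no cubic part, then $m_3=j_3=0$. In this case, if $-i\fs$ is the symmetrized quartic symbol of $S$, the symbols of $m_4,j_4$ satisfy $\fs+\Phi m_4=\Delta j_4$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider a cubic or quartic term $-i\Lambda(\fs)$, with $\fs$ real and symmetric in the arguments of equal sign. We claim that $\fs/\Phi$ is a tame symbol on the hyperplane $\Delta=0$.

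If the term is not gauge invariant, then either all signs agree or exactly one differs from the others. So $|\Phi|\gtrsim\langle k\rangle^{-1}$ by \eqref{nonres}, and the claim follows.

Otherwise the signs are $(+,-,+,-)$. Since $S$ is real-valued,
\[
\fs(k_1,k_2,k_3,k_4)=-\fs(k_2,k_1,k_4,k_3).
\]
On the hyperplane put $\xi=k_2-k_1$ and $\zeta=k_4-k_1$. Then $\fs$ vanishes for $\xi=0$, and by symmetry for $\zeta=0$. On the other hand,
\[
\Phi=\xi\zeta\int_0^1\!\!\int_0^1\om''(k_1+a\xi+b\zeta)\,da\,db,
\]
and the integral is $\gtrsim\langle k\rangle^{-3}$. This proves the claim.

Extend $-\fs/\Phi$ constantly in the normal direction, and multiply it by an even cutoff in $\Delta$ which equals one near zero. Call the result $m$. By (D), the symbol $j=(\fs+\Phi m)/\Delta$ is tame. Both $m$ and $j$ are supported within a bounded distance of the support of $\fs$. The sum
\[
-i\Lambda(\fs)+\p_t\Lambda(m)+\p_x\Lambda(j)
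\]
consists of the terms in which one argument of $\Lambda(m)$ is replaced by the nonlinearity in \eqref{u}. These terms have higher degree and again satisfy the hypotheses. We apply this step first to the cubic terms and then to the quartic terms.

The remaining terms of degree at least six are admissible by (II). In a quintic term, write the first argument as $h=\om^{-1}Du$ and use
\begin{equation}\label{odd}
k_1\sum_i\iota_i=\Delta+\sum_i\iota_i(k_1-k_i).
\end{equation}
Here $\sum\iota_i\neq0$. The term with $\Delta$ is an $x$-derivative and defines $j_5$. Each of the other terms has a difference pair and three further differentiated factors, so it is admissible by (I). Finally we take real parts.
\end{proof}

\subsection{\textbf{The cubic coefficient}}
Define
\[
B=\sum_{\iota_1,\iota_2}\Lambda\Big(\frac{\alpha/4}{\om(\Delta)-\Phi};h^{\iota_1},h^{\iota_2}\Big),\qquad \tu=u+DB .
\]
The symbols are tame by \eqref{nonres}. We never invert the map $u\mapsto\tu$.

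\begin{lemma}\label{NF}
We have $\p_t\tu=-i\om\tu-\p_xG$, where $G$ is a tame expression in $h,\bar h$ of degree at least three with real symbols. Its part of type $\Lambda(g;h,\bar h,h)$ satisfies
\begin{equation}\label{g0}
g(k,k,k)=g_0(k):=\tfrac38\beta+\tfrac13\alpha^2k^2>0 .
\end{equation}
\end{lemma}
\begin{proof}
Along the linear flow, $(i\p_t-\om)B=-\alpha w^2$. Thus $G$ is the sum of $F(w)-\alpha w^2$ and the terms obtained from $B$ by replacing one argument $h^\iota$ with $\iota D^2\om^{-1}F(w)$.

To find $g(k,k,k)$, take $h=e^{ikx}$ and compute the coefficient of $e^{ikx}$ in the cubic part of $G$. The term $\beta w^3$ contributes $3\beta/8$. The function $\alpha D^2\om^{-1}w^2$ has no constant term, and its second harmonic has coefficient $\alpha k^2/\om(2k)$. Hence $B$ contributes
\[
2\cdot\frac\alpha4\cdot\frac{\alpha k^2}{\om(2k)}\Big(\frac1{2\om(k)-\om(2k)}-\frac1{2\om(k)+\om(2k)}\Big)=\frac{\alpha^2k^2}3,
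\]
since $4\om(k)^2-\om(2k)^2=3$.
\end{proof}

\subsection{\textbf{Localized conservation laws}}
Let
\[
p(k_1,k_2)=\int_0^1\om'\big(\tau k_1+(1-\tau)k_2\big)\,d\tau .
\]
Thus $\om(k_1)-\om(k_2)=(k_1-k_2)p$ and $p(k,k)=\om'(k)$.

\begin{proposition}\label{law}
Let $\vartheta(k_1,k_2)$ be a real symmetric tame symbol supported in $\langle k_1\rangle\sim\langle k_2\rangle\sim\la$. There are real-valued tame expressions of level $\la$,
\begin{align*}
\rho[\vartheta]&=\Lambda(\vartheta;\tu,\bar\tu)+m_4[\vartheta],\\
j[\vartheta]&=\Lambda(p\vartheta;\tu,\bar\tu)+2\re\Lambda(\vartheta;G,\bar\tu)+j_4[\vartheta]+j_5[\vartheta],
\end{align*}
with $m_4,j_4,j_5$ as in Lemma \ref{divide}(b), such that
\begin{equation}\label{lawb}
\|\rho[\vartheta]\|_*\lesssim\e^2\la^{N-2s},\qquad
\|\p_t\rho[\vartheta]+\p_xj[\vartheta]\|_1\lesssim\e^{17/5}\la^{N-2s}.
\end{equation}
At $k_1=\dots=k_4=k$, the gauge invariant symbols of $m_4[\vartheta]$ and $j_4[\vartheta]$ satisfy
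\begin{equation}\label{diag}
j_4-\om'(k)m_4=\tfrac12\om(k)g_0(k)\frac d{dk}\vartheta(k,k)+\kappa(k)\vartheta(k,k),
\end{equation}
where $\kappa$ does not depend on $\vartheta$.
\end{proposition}
\begin{proof}
By Lemma \ref{NF},
\[
\p_t\Lambda(\vartheta;\tu,\bar\tu)+\p_x\big[\Lambda(p\vartheta;\tu,\bar\tu)+2\re\Lambda(\vartheta;G,\bar\tu)\big]
=S:=2\re\Lambda(\vartheta;G,\p_x\bar\tu).
\]
Since $\p_x\tu=i\om h+\p_xDB$, the source $S$ satisfies the hypotheses of Lemma \ref{divide} and has no cubic part. That lemma, \eqref{fixed} and Corollary \ref{sum}(i) give \eqref{lawb}.

The gauge invariant quartic part of $S$ is
\[
-i\Lambda\big(\vartheta(k_1-k_2+k_3,k_4)\,\om(k_4)\,g(k_1,k_2,k_3);h,\bar h,h,\bar h\big)+\text{complex conjugate}.
\]
Restrict to the line $k_1=k_3=k+\tau/4$, $k_2=k_4=k-\tau/4$, on which symmetrization has no effect. There
\[
\fs=\varphi(\tau)-\varphi(-\tau),\qquad
\varphi(\tau)=\vartheta(k+\tfrac34\tau,k-\tfrac14\tau)\,\varphi_0(\tau),
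\]
where $\varphi_0$ is independent of $\vartheta$ and $\varphi_0(0)=\om(k)g_0(k)$. Also $\Delta=\tau$ and $\Phi=\om'(k)\tau+O(\tau^3)$. Differentiating $\fs+\Phi m_4=\Delta j_4$ at $\tau=0$ gives $j_4-\om'm_4=2\varphi'(0)$. This is \eqref{diag}, with $\kappa=2\varphi_0'(0)$.
\end{proof}

\section{\textbf{The modified energy for the high frequency terms}}

The loss $\la^N$ in \eqref{lawb} is not acceptable in the energy estimate. We now remove it. Fix $\la\ge2$ and let $A=\Pi_\la\mathbf 1_{k>0}$. Negative frequencies are covered by the symmetry $u(t,x)\mapsto-u(t,-x)$.

Put
\[
w_<=\sum_{\mu\le2^{-12}\la^{1/2}}w_\mu,\qquad b=\sqrt{\sigma'(w_<)}-1 .
\]
The sum may be empty. We call a factor \emph{low} if its dyadic frequency is at most $2^{-11}\la^{1/2}$.

Let $\cP_l$ denote any expression whose monomials consist of two factors of frequency $\sim\la$ and at least $l$ low differentiated factors, with weights at most $C^n\la_3^N$. Note that these weights involve only the low frequencies. Let $\cH$ denote any real-valued high expression of level $\la$ which satisfies the hypotheses of Lemma \ref{divide}.

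In a term of class $\cP_2$, pair each of the two large frequencies with a low one and apply \eqref{B2}. Together with \eqref{B1}, this gives
\begin{equation}\label{Pb}
\|\cP_1\|_*\lesssim\e^3c_\la^2,\qquad \|\cP_2\|_1\lesssim\e^{16/5}c_\la^2 .
\end{equation}

\begin{proposition}\label{high}
There are real-valued expressions
\[
\cM=|Au|^2+\cP_1+m_3+m_4,\qquad
\cJ=\Lambda(p;Au,\overline{Au})+\cP_1+j_3+j_4+j_5,
\]
where $m_3,m_4,j_3,j_4,j_5$ are tame, high at level $\la$, and as in Lemma \ref{divide}(b), such that
\begin{equation}\label{highb}
\|\cM-|Au|^2\|_*+\|\p_t\cM+\p_x\cJ\|_1\lesssim\e^3c_\la^2 .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1. Paralinearization.} Call $A'$ a $\la$-multiplier if it is real, is supported in $\la/16\le|k|\le16\la$, and satisfies $|\p^lA'|\lesssim_l\la^{-l}$. Let $\tilde\Pi$ be an even cutoff at scale $\la$, equal to one for $\la/32\le|k|\le32\la$ and supported in $\la/64\le|k|\le64\la$. Expanding $F$ at $w_<$, we get
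\begin{equation}\label{para}
\p_xA'F(w)=F'(w_<)\p_xA'w+[\p_xA',F'(w_<)]\tilde\Pi w+R,
\end{equation}
where
\[
R=\p_xA'\big[F(w_<)+F'(w_<)(w-w_<-\tilde\Pi w)+O((w-w_<)^2)\big].
\]
The last term stands for the corresponding power series.

The product of $R$ with a factor of frequency $\sim\la$, and with any low factors, is high at level $\la$. For the last term of $R$ this holds because it has two factors of frequency $\gtrsim\la^{1/2}$ and output frequency $\sim\la$. A piece of the first two terms vanishes unless $n\la^{1/2}\gtrsim\max(\la,\la_1)$. In that case $\max(\la,\la_1)\lesssim n^2$, and the required inequalities are trivial.

The kernel $K$ of $\p_xA'$ satisfies $\int|zK(z)|\,dz\lesssim1$. So the commutator in \eqref{para} is a superposition, with bounded weight, of products of translates of $\p_xF'(w_<)$ and $\tilde\Pi w$.

\emph{Step 2. The good unknown.} Suppose that $A'$ is supported in $k>0$, and set
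\[
U'=A'u+bA'w,\qquad \nu(k)=\om(k)-k=O(\la^{-1}).
\]
We use \eqref{u}, \eqref{para}, the identity $F'(w_<)=2b+b^2$, and $i\om=\p_x+i\nu$. The first order terms combine to give
\begin{equation}\label{good}
\big(\p_t+(1+b)\p_x\big)U'=-i\nu A'u+\ell'-R,
\end{equation}
where
\[
\ell'=\big(\p_tb+(1+b)\p_xb\big)A'w+ib\,\nu A'w-[\p_xA',F'(w_<)]\tilde\Pi w .
\]
The function $\p_tw_<$ is linear in the low part of $h$. Hence every monomial of $\ell'$ has one factor of frequency $\sim\la$ and at least one low factor, and its weight involves only the low frequencies.

Let $U$ be this unknown for $A'=A$. Since
\[
2\re\big(-i\,\overline{Au}\;\nu Au\big)=-\p_x\Lambda(p-1;Au,\overline{Au}),
\]
equation \eqref{good} gives
\begin{equation}\label{U2}
\p_t|U|^2+\p_x\big[\Lambda(p;Au,\overline{Au})+\cP_1\big]=r_3+\cP_2+\cH .
\end{equation}
Here $r_3$ is a sum of trilinear terms $-i\Lambda(\fs;h^\iota,u^{\iota_1},u^{\iota_2})$. Their symbols $\fs(\xi,k_1,k_2)$ are real, are supported where $\xi$ is low and $\la/4\le|k_1|,|k_2|\le4\la$, and satisfy
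\begin{equation}\label{symb}
|\p_\xi^{l_0}\p_{k_1}^{l_1}\p_{k_2}^{l_2}\fs|\lesssim\langle\xi\rangle^{N_l}\la^{-l_1-l_2}.
\end{equation}
Each term contains $Au$ or its conjugate. So either $\iota_1=\iota_2$, or the signs are opposite and $k_1,k_2>0$.

\emph{Step 3. Equal signs.} Here $|\Phi|\sim\la$. We add the density with symbol $-\fs/\Phi$, which satisfies \eqref{symb} with an extra factor $\la^{-1}$. Its linear time derivative cancels the given term of $r_3$.

When the nonlinearity falls on an argument of frequency $\sim\la$, we use \eqref{para}. The factor $\la^{-1}$ compensates the derivative, and the result is $\cP_2+\cH$. When it falls on the low argument, we split
\begin{equation}\label{lowsplit}
F(w)=F(w_<)+\big(F(w)-F(w_<)\big).
\end{equation}
The first part gives $\cP_2$. The second part contains a factor of frequency $\gtrsim\la^{1/2}$ and gives $\cH$.

\emph{Step 4. Opposite signs.} Take $(\iota_1,\iota_2)=(+,-)$. On $\Delta=0$ we have $k_2=k_1+\iota\xi$, and
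\[
|\Phi|\ge\om(\xi)-|\xi|\ge\frac1{2\om(\xi)},\qquad
|\p_{k_1}^l\Phi|\lesssim\langle\xi\rangle\la^{-l}\quad(l\ge1).
\]
Regard $-\fs/\Phi$ on this plane as a function of $(\xi,k_1)$. Multiply it by a cutoff in $k_2/\la$, equal to one on $[1/8,8]$ and supported in $[1/10,10]$. The resulting symbol $m$ satisfies \eqref{symb}. The symbol $\fs+\Phi m$ satisfies \eqref{symb} with an extra factor $\la$, and it vanishes on $\Delta=0$. By Taylor's formula in $k_2$, its quotient by $\Delta$ satisfies \eqref{symb}. So the linear time derivative of $\Lambda(m)$ cancels the given term of $r_3$, up to a flux of class $\cP_1$.

The nonlinear time derivative of $\Lambda(m)$ would lose a derivative, so we modify this density. Expand $m$ in a real Fourier series in $(k_1/\la,k_2/\la)$. This writes $\Lambda(m)$ as a rapidly convergent sum of terms
\[
\varphi\,A_1u\,\overline{A_2u}.
\]
Here $A_1,A_2$ are $\la$-multipliers supported in $k>0$, and $\varphi$ or $\bar\varphi$ is a real tame multiplier applied to the low part of $h$. Replace each such term by $\varphi U_1\overline{U_2}$, where $U_l=A_lu+bA_lw$. By \eqref{good} and \eqref{lowsplit}, after taking real parts,
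\[
\p_t(\varphi U_1\overline{U_2})+\p_x\big((1+b)\varphi U_1\overline{U_2}\big)=\cP_1+\cH .
\]
Therefore the part of $\p_t(\varphi U_1\overline{U_2})$ of degree at least four has the form $\p_x\cP_2+\cP_2+\cH$. Its cubic part is the linear time derivative of $\varphi A_1u\overline{A_2u}$, as required.

\emph{Step 5. Conclusion.} Adding these corrections to \eqref{U2}, we arrive at
\[
\p_t\big[|Au|^2+\cP_1\big]+\p_x\big[\Lambda(p;Au,\overline{Au})+\cP_1\big]=\cP_2+\cH .
\]
All the densities introduced above have real symbols, so the term $\cH$ does have purely imaginary symbols. We apply Lemma \ref{divide} to it. The bounds \eqref{fixed}, \eqref{Pb} and Corollary \ref{sum}(ii) give \eqref{highb}.
\end{proof}

\section{\textbf{The interaction estimates}}

For each $\mu$ choose $O(\mu^7)$ real bump functions $\psi$ with $\sum\psi^2=1$ on the support of $\Pi_\mu$. Each of them is adapted to an interval of length $\eta\mu^{-6}$ which meets that support. Here $\eta$ is a small absolute constant, chosen after $\Gamma$. We call $a=\psi^2$ a \emph{window} at frequency $\mu$.

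We shall use the following consequence of rescaling. Suppose a symbol has bounded derivatives and vanishes at a point of a cube of side $\delta\le1$. After localization to that cube, its kernel has $L^1$ norm $O(\delta)$.

\subsection{\textbf{Waves of comparable frequency}}

\begin{proposition}\label{comp}
For $\Gamma^{-1}\le\la/\mu\le\Gamma$ and all $z$,
\[
\|\p_x(u_\la\bar u_\mu^z)\|_2+\|u_\la^zh_\mu^2\|_2\lesssim\e^2\la^{N-37s/20}.
\]
\end{proposition}
\begin{proof}
Let $a=\psi^2$ and $a'=\psi'^2$ be windows at the frequencies $\mu$ and $\la$. With $\vartheta=a(k_1)a(k_2)$, Proposition \ref{law} defines
\[
(\rho,j)=(\rho[\vartheta],j[\vartheta]),\qquad (\pi,e)=(\rho[p\vartheta],j[p\vartheta]).
\]
Define $\rho',j',\pi',e'$ in the same way from $a'$, and translate them by $z$. Apply Lemma \ref{cross} to $(\pi,\rho')$ and to $(\rho,\pi')$. By \eqref{lawb},
\begin{equation}\label{Mor}
\Big|\iint(\rho e'+e\rho'-j\pi'-\pi j')\,dxdt\Big|\lesssim\e^4\la^{N-4s}.
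\end{equation}
The integrand is tame and of level $\la$, and all its monomials satisfy $\la_4\gtrsim_n\la$. We call a term \emph{negligible} if its integral is $O(\e^4\la^{N-37s/10})$. By Corollary \ref{sum}(iii), this covers all terms of degree at least seven with four differentiated factors. It also covers all sextic terms with a difference pair and two other differentiated factors. Because we integrate in $x$, we may assume that $\Delta=0$ in every symbol.

\emph{The quartic term.} Put $f=a\tu$ and $f'=a'\tu^z$. The products of the terms quadratic in $\tu$ add up to
\[
\Lambda\big((p(k_1,k_2)-p(k_3,k_4))^2;f,\bar f,f',\bar f'\big).
\]
On $\Delta=0$ we have $k_1-k_4=k_2-k_3$, and
\begin{equation}\label{q}
p(k_1,k_2)-p(k_3,k_4)=(k_2-k_3)\,q .
\end{equation}
Here $q$ is an average of $\om''$ over convex combinations of $k_1,\dots,k_4$. So $q\gtrsim\la^{-3}$, and $q$ has bounded derivatives. Let $q_0$ be its value at one point of the product of the windows. For small $\eta$, the localized symbol $q^2-q_0^2$ has a kernel of norm at most $q_0^2/2$. The symbol $(k_1-k_4)(k_2-k_3)$ corresponds to $|\p_x(f\bar f')|^2$. Hence the integral of the quartic term is at least
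\begin{equation}\label{quart}
q_0^2\|\p_x(f\bar f')\|_2^2-\tfrac12q_0^2\mathcal X^2,\qquad
\mathcal X=\sup_z\|\p_x(a\tu\,\overline{a'\tu^z})\|_2 .
\end{equation}

\emph{The terms containing $G$.} The parts of $e$ and $j$ which contain $G$, multiplied by the quadratic parts of $\rho'$ and $\pi'$, combine into
\[
2\re\Lambda\big(p(k_1,k_2)-p(k_3,k_4);aG,\bar f,f',\bar f'\big).
\]
By \eqref{q}, the sextic part of this expression has a difference pair, formed by the second and third arguments. It also has three differentiated factors in $G$. Its higher parts have at least four differentiated factors. So the whole expression is negligible. The same holds with the primed and unprimed quantities exchanged.

\emph{The sextic terms.} All remaining terms of degree at least seven have four differentiated factors and are negligible. We are left with
\[
\Sigma=m_4[\vartheta]\,e_2'+j_4[p\vartheta]\,\rho_2'-j_4[\vartheta]\,\pi_2'-m_4[p\vartheta]\,j_2'
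\]
and its counterpart with the primes exchanged. The subscript $2$ denotes the part quadratic in $u^z$.

In the terms of $\Sigma$ which are not gauge invariant, apply \eqref{odd} to one argument $h$. This produces a difference pair and leaves at least two other differentiated factors. So these terms are negligible.

The gauge invariant part of $\Sigma$ is $\Lambda(\Theta;h,\bar h,h,\bar h,u^z,\bar u^z)$, where $\Theta$ is tame and independent of $z$. When all six frequencies equal $k$,
\[
\Theta=a'^2\Big[\big(j_4[p\vartheta]-\om'm_4[p\vartheta]\big)-\om'\big(j_4[\vartheta]-\om'm_4[\vartheta]\big)\Big].
\]
Insert \eqref{diag}. The terms with $\kappa$ cancel, and
\[
\Theta=\tfrac12\om g_0\,a'^2\Big[\frac d{dk}(\om'a^2)-\om'\frac d{dk}a^2\Big]=\cK^4a^2a'^2,\qquad
\cK=\Big(\frac{g_0}{2\om^2}\Big)^{1/4}.
\]
By \eqref{g0}, both $\cK$ and $\cK^{-1}$ are tame. The nonnegative expression $|\cK\psi h|^4|a'u^z|^2$ has the same symbol as $\Sigma$ on this diagonal. By (D), the difference of the two symbols is a combination of the forms $k_i-k_5$, so its contribution is negligible. The counterpart of $\Sigma$ is treated in the same way and is nonnegative up to negligible terms.

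\emph{Conclusion.} From \eqref{Mor} and \eqref{quart} we obtain, for every $z$,
\[
q_0^2\|\p_x(f\bar f')\|_2^2-\tfrac12q_0^2\mathcal X^2+\|a'u^z(\cK\psi h)^2\|_2^2\lesssim\e^4\la^{N-37s/10}.
\]
Since $\mathcal X$ is finite, taking the supremum in $z$ gives
\begin{equation}\label{XY}
\mathcal X+\sup_z\|a'u^z(\cK\psi h)^2\|_2\lesssim\e^2\la^{N-37s/20}.
\end{equation}
Now $u_\la=\sum\Pi_\la a'u$ and $h_\mu=\sum(\Pi_\mu\psi\cK^{-1})\cK\psi h$. Therefore \eqref{holder} and \eqref{XY} prove the asserted bound for $u_\la^zh_\mu^2$.

This bound holds for all comparable pairs of frequencies. Combining it with \eqref{triple}, we see that every product of three factors, two of them differentiated, has $L^2$ norm
\begin{equation}\label{triple2}
\lesssim\e^2(\la_1\la_2)^{N-37s/40}\la_3^{-1}.
\end{equation}
Finally, replacing $\tu$ by $u$ in $\p_x(f\bar f')$ produces tame cubic and quartic terms with $\la_2\gtrsim\la$. They have two and four differentiated factors, respectively. We estimate them by \eqref{triple2}, placing the lowest factor of a quartic term in $L^\infty$. Their $L^2$ norm is $O(\e^2\la^{N-37s/20})$. Summation over the windows completes the proof.
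\end{proof}

\subsection{\textbf{Waves of separated frequency}}

\begin{proposition}\label{sep}
If $\Gamma$ is large enough, then for $\la\ge\Gamma\mu$ and all $z$,
\[
\|u_\la u_\mu^z\|_2\lesssim\e^{17/10}c_\la\mu^{N-s/4}.
\]
\end{proposition}
\begin{proof}
Let $A,\cM,\cJ$ be as in Proposition \ref{high}. Let $a$ be a window at frequency $\mu$, and let $(\rho,j)$ be the pair of Proposition \ref{law} for $\vartheta=a(k_1)a(k_2)$. Lemma \ref{cross}, \eqref{lawb} and \eqref{highb} give
\begin{equation}\label{Mor2}
\Big|\iint(\cJ\rho^z-\cM j^z)\,dxdt\Big|\lesssim\e^4c_\la^2\mu^{N-2s}.
\end{equation}
This time we expand $\tu=u+DB$ throughout. The quartic part of the integrand is
\[
\Lambda\big(p(k_1,k_2)-p(k_3,k_4);Au,\overline{Au},au^z,\overline{au^z}\big).
\]
Choose $k_0$ in the window with $|k_0|\le2\mu$. The relative speed of the two waves satisfies
\[
1-\om'(k_0)\ge\frac1{2\om(k_0)^2}\ge\frac1{10\mu^2}.
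\]
After localization, the symbols $p(k_1,k_2)-1$ and $p(k_3,k_4)-\om'(k_0)$ have kernels of norm $O(\la^{-2})$ and $O(\eta\mu^{-6})$. For large $\Gamma$ and small $\eta$, the integral of the quartic part is therefore at least
\begin{equation}\label{quart2}
\frac1{10\mu^2}\Big(\|Au\,au^z\|_2^2-\frac12\sup_{z'}\|Au\,au^{z'}\|_2^2\Big).
\end{equation}

We check that all other monomials are admissible. Those of degree at least six have four differentiated factors. A quintic monomial is the product of a quadratic and a cubic part. It contains a factor coming from $au^z$, and a factor of frequency at least $\la/C_0$ coming from $\cM$ or $\cJ$. The constant $C_0$ is absolute and does not depend on $\Gamma$. So these two factors are separated if $\Gamma$ is large, and we now fix $\Gamma$. Two of the other three factors are differentiated.

These monomials contain no difference pair. They satisfy $\la_2\gtrsim_n\max(\la,\la_1)$ and $\la_3\gtrsim_n\mu$. We claim that their weights are at most
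\begin{equation}\label{weight}
C^n(1+\la_1/\la)^N\la_3^N .
\end{equation}
For the high parts of $\cM$ and $\cJ$ this follows from $\la_3\gtrsim_n\la^{1/2}$. The other parts of $\cM$ and $\cJ$ contain two factors of frequency $\sim\la$, and their own weights are at most $C^n\la_3^N$. Let $K$ be the largest frequency in the accompanying part of $\rho$ or $j$, whose weight is at most $C^nK^N$. Then $\la_3\gtrsim\min(K,\la)$, so $K\lesssim(1+\la_1/\la)\la_3$. This proves \eqref{weight}.

By \eqref{M1} and \eqref{weight}, these monomials contribute $O(\e^{17/5}c_\la^2\mu^{N-s/2})$ in total. Combine this with \eqref{Mor2} and \eqref{quart2}, and take the supremum in $z$. We obtain
\[
\sup_z\|Au\,au^z\|_2^2\lesssim\e^{17/5}c_\la^2\mu^{N-s/2}.
\]
It remains to sum over the windows and to add the negative frequencies of $u_\la$.
\end{proof}

\section{\textbf{The uniform estimates}}

\begin{proof}[Proof of Proposition \ref{boot}]
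Let $\la\ge2$. Integrate the conservation law of Proposition \ref{high} in $x$ and $t$, and add the positive and negative frequencies. This gives
\[
\|u_\la(t)\|_{L^2}^2\le\|u_\la(0)\|_{L^2}^2+C\e^3c_\la^2\le(1+C\e)\e^2c_\la^2 .
\]
For $\la=1$ the same bound follows from Proposition \ref{law} with $\vartheta=\Pi_1(k_1)\Pi_1(k_2)$, together with \eqref{fixed}. This improves \eqref{B1}.

Proposition \ref{comp} improves \eqref{B3}, because $N-37s/20\le-9s/5$ for large $s$.

Proposition \ref{sep} improves \eqref{B2} when $\la\ge\Gamma\mu$. When $8\mu\le\la<\Gamma\mu$, the spectrum of $u_\la\bar u_\mu^z$ lies in $|k|\ge\la/4$. Hence
\[
\|u_\la u_\mu^z\|_2\lesssim\|\p_x(u_\la\bar u_\mu^z)\|_2\lesssim\e^2\la^{-9s/5}\le\e^2c_\la\mu^{-s/10}.
\]
Only finitely many exponents $N$ have occurred, and none depends on $s$. So $s_0$ can be chosen as an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
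Assume first that $u(0)\in H^\infty$. On the interval of existence, the best constants in \eqref{B1}--\eqref{B3} are finite and continuous in $T$. The bounds hold for small $T$. By Proposition \ref{boot}, they hold for every $T$ in the interval of existence. In particular
\[
\|u(t)\|_{H^s}^2\lesssim\e^2\sum_\la\la^{2s}c_\la^2\lesssim\e^2,
\]
so the solution exists for all $t\ge0$. The improved bound \eqref{B3} gives
\[
\|h_\la\|_6^3\lesssim\sup_z\|u_\la^zh_\la^2\|_2\lesssim\e^2\la^{-9s/5},
\]
and summation in $\la$ yields the $L^6$ bounds. Negative times follow from the time reversibility of \eqref{KG}. General data in $H^s$ are obtained by approximation, using the uniform bounds and continuous dependence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Existence, uniqueness and the Sobolev bound follow from Theorem \ref{T2} and the change of variables in Section 3.1. We have $w=\re h$ and $\p_tw=-\re(i\om h)$. In Eulerian variables, $n-1=-nw$ and $\p_xv=n\,\p_tw$, where $n$ is again the density. This gives the $L^6$ bound.

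The functions $n-1$ and $\p_xv$ are uniformly Lipschitz in $(t,x)$ and belong to $L^6(\R^2)$. Hence they tend to zero uniformly in $x$ as $|t|\to\infty$. Finally, apply the inequality $\|f\|_{L^\infty}^3\lesssim\|f\|_{L^2}^2\|\p_xf\|_{L^\infty}$ to $f=E$ and $f=v$.
\end{proof}

\end{document}
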